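\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\G{\mathbb G}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\n{\mathfrak n}
\def\y{\mathfrak y}
\def\z{\mathfrak z}
\def\E{\mathcal E}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\MCP{\mathrm{MCP}}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[H-semiconcavity and measure contraction in arbitrary step]{Horizontal semiconcavity on Carnot groups of arbitrary step and applications to the measure contraction property}
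\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the squared Carnot-Carath\'eodory distance is horizontally semiconcave on every Carnot group that satisfies a trace identity for the adjoint action. The identity holds in step 2, on all complex Carnot groups, and on all metabelian Carnot groups of Yang-Mills type. The proof also shows that every minimizing geodesic in these groups is normal. As an application, they all satisfy the measure contraction property $\MCP(0,N)$ for some finite $N$. This property therefore occurs in every step and every rank at least three, and on indecomposable groups whose distance is not locally Lipschitz away from the diagonal.
\end{abstract}

\subjclass[2020]{53C17, 53C23, 49J15, 93B05}
\keywords{Carnot groups, horizontal semiconcavity, measure contraction property, normal geodesics}

\maketitle

\section{Introduction}

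An upper bound for the second derivatives of the squared distance is one of the most useful forms of a lower curvature bound. On a complete Riemannian manifold with nonnegative sectional curvature, the squared distance from a point is semiconcave. With nonnegative Ricci curvature the trace of this estimate survives. It limits the loss of volume when a set is contracted to a point along geodesics. Ohta \cite{O07} and Sturm \cite{S06} turned this last statement into a definition, the measure contraction property (MCP for short), which makes sense on metric measure spaces.

For Carnot groups, the MCP was proved by Juillet \cite{J09} in the Heisenberg groups, by Rifford \cite{R13} in ideal groups, and by Rizzi \cite{R16} in corank 1. Badreddine and Rifford \cite{BR20} obtained it whenever the Carnot-Carath\'eodory distance (CC distance) is locally Lipschitz in charts away from the diagonal. This covers step 2. Building on their work, Dragoni, Liu and Zhang \cite{DLZ24} showed that in step 2 the squared distance is horizontally semiconcave (h-semiconcave) on the whole group.

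In higher step most of the recent results are negative. H-semiconcavity fails on the Engel group \cite{MM16}. Borza and Rizzi \cite{BoR25} disproved the MCP for the Engel group, for all filiform groups of step at least 3, and for the free groups of step 3. They point out that the positive theory has been confined to Lipschitz distances. They also suspect that both the Lipschitz regularity and the MCP are lost in the presence of a Goh-Legendre geodesic, at least when the Legendre condition holds in a strong sense. To our knowledge, two questions have remained open. Are there Carnot groups of arbitrarily large step with the MCP? Apart from direct products, can a Carnot group have the MCP when its distance is not Lipschitz?

We answer both questions affirmatively. Call a Carnot group $\G$ \emph{balanced} if the first layer $V$ of its Lie algebra has a basis $e_1,\dots,e_m$ such that
\begin{equation}\label{bal}
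\sum_{i=1}^m\,[e_i,\Ad_p e_i]=0\qquad\text{for all }p\in\G .
\end{equation}
The basis need not be orthonormal, so the condition does not involve the metric.

\begin{theorem}\label{main}
Let $\G$ be a balanced Carnot group of any step, and let $d$ be the CC distance of any scalar product on $V$. Then:
\begin{enumerate}[\rm(i)]
\item every minimizing geodesic is normal, and hence real analytic;
\item $d^2(\cdot,0)$ is h-semiconcave in $\G$;
\item $\G$ satisfies $\MCP(0,N)$ for some $N<\infty$.
\end{enumerate}
\end{theorem}

Every step 2 group is balanced. The new cases include the following.

\begin{corollary}\label{cor}
The conclusions of Theorem \ref{main} hold on every complex Carnot group, regarded as a real one. They also hold on every metabelian Carnot group for which $\sum_i[e_i,[e_i,v]]=0$ for all $v\in V$. Moreover:
\begin{enumerate}[\rm(a)]
\item for all $m\ge3$ and $s\ge2$, some Carnot group of rank $m$ and step $s$ has the MCP;
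\item for all $s\ge4$, some indecomposable Carnot group of step $s$ has the MCP, although it contains a Goh-Legendre geodesic and its distance is not locally Lipschitz away from the diagonal.
\end{enumerate}
\end{corollary}

Thus each counterexample among the groups of \cite{BoR25} acquires the MCP after complexification. The bound $m\ge3$ in (a) matches \cite{BoR25}, where rank 2 is excluded in step at least 3, assuming the minimizing Sard property. The Legendre form of the geodesic in (b) vanishes. So the word ``strong'' cannot be dropped from the conjecture of Borza and Rizzi, even for indecomposable groups. The condition on metabelian groups is the Yang-Mills condition, familiar from \cite{BG17}.

Part (i) of the theorem is a case of the regularity problem for sub-Riemannian geodesics. Normality is classical in step 2 and was recently proved for geodesic orbit manifolds \cite{AYZZ26}. It fails in general Carnot groups \cite{GK95}, and minimizers of real analytic structures need not be smooth \cite{CJ25,RSS26}.

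Our plan follows \cite{DLZ24}: we bound the horizontal second differences of $d^2$ on the unit sphere, spread the bound by dilations, and take the trace. Passing from such a bound to the MCP is an idea of \cite{BR20}. The difficulty is the first step. When the endpoint of a geodesic is moved horizontally, an error of higher order appears in the other layers. In \cite{DLZ24} it is absorbed by the Euclidean Lipschitz bound, which is false in our groups. We cancel the error exactly instead. To do so we lift the perturbations of a curve to a universal nilpotent group, in the spirit of \cite{RS76}, and prove a controllability lemma there. Its proof adapts Krener's maximal rank argument \cite{K74} and Sussmann's use of symmetries \cite{Su87}.

The cost of this correction has to be uniform over all geodesics. Some finite order information is needed for that, as the smooth step 2 counterexample of Rizzi and Zhang \cite{RZ26} shows. In \cite{BR20} it comes from bounded covectors, which are not available here. We approximate a sequence of geodesics by controlled extremals and blow up the difference. Each blow-up raises the rank of a limiting differential, so the process stops.

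We do not classify all Carnot groups with the MCP, and we do not claim that \eqref{bal} is necessary. Our constants come from compactness and are not explicit.

Section \ref{sec:pre} fixes the notation and gives examples of balanced groups. In Section \ref{sec:tame} we prove the semiconcavity estimate along a special class of sequences of geodesics, which we call tame. Section \ref{sec:gen} reduces the general case to this one. Section \ref{sec:cons} contains the sub-Laplacian bound and the non-Lipschitz examples, and Section \ref{sec:mcp} the application to the MCP. The facts we need about tame sequences are proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Carnot groups}

We identify every simply connected nilpotent Lie group with its Lie algebra through the exponential map. The product is written $p\cdot q$, the identity is $0$, and $p^{-1}=-p$. Homomorphisms of Lie algebras are then also homomorphisms of groups.

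A \emph{Carnot group} $\G$ of step $s$ has Lie algebra $\g=\g_1\oplus\dots\oplus\g_s$, where $[\g_1,\g_j]=\g_{j+1}$ and $\g_s\ne\{0\}=\g_{s+1}$. We put $V=\g_1$ and call $m=\dim V$ the rank. The dilation $\delta_r$ is the automorphism that multiplies $\g_j$ by $r^j$. Lebesgue measure $\mathcal L$ is a bi-invariant Haar measure.

Fix a scalar product $\la\cdot,\cdot\ra$ on $V$. We use the same symbol for the scalar product of $L^2(I;V)$, whose norm is $\|\cdot\|$. An orthonormal basis of $V$ gives left-invariant fields $X_1,\dots,X_m$, the horizontal gradient $\nabla_H$, and the sub-Laplacian $\Delta_H=\sum_iX_i^2$. The CC distance $d$ is left-invariant. The function $d_0=d(\cdot,0)$ satisfies $d_0\circ\delta_r=r\,d_0$, and $d_0(h)=|h|$ for $h\in V$. Moreover $|\nabla_Hd_0|=1$ almost everywhere \cite{MSC01}.

\subsection{Endpoint map and balanced Carnot groups}

Let $\h$ be a nilpotent Lie algebra of step at most $s$, and let $I$ be a compact interval. A \emph{system} in $\h$ is a map $g\in L^2(I;\Hom(V,\h))$. For a control $v\in L^2(I;V)$, let $y^g_v$ be the solution of
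\[
y^{-1}\dot y=g(t)v(t)
\]
that starts from $0$ at the left end of $I$. Its final point is denoted by $\E^g(v)$. This is a finite sum of iterated integrals, hence a continuous polynomial in $(g,v)$. If $g_k\to g$ uniformly, $g$ is bounded and $v_k\rightharpoonup v$ weakly, then $\E^{g_k}(v_k)\to\E^g(v)$.

Given a control $w$, we define a system in $\h$ and a system in $\h\oplus\R$ by
\[
g[w](t)=\Ad_{y^g_w(t)}\circ\, g(t),\qquad \hat g[w](t)e=\big(g[w](t)e,\ \la w(t),e\ra\big).
\]
Differentiation in $t$ gives
\begin{equation}\label{pert}
y^g_{w+v}=y^{g[w]}_v\cdot y^g_w,\qquad
\E^{\hat g[w]}(v)=\big(\E^g(w+v)\cdot\E^g(w)^{-1},\ \la w,v\ra\big).
\end{equation}
In particular, the right-trivialized differential of $\E^g$ at $w$ is $v\mapsto\int_I g[w]v\,dt$. We call $w$ \emph{regular} if this map is onto. For $\eta\in\h^*$ we define $\Psi^g_\eta(w):I\to V$ by
\[
\la\Psi^g_\eta(w)(t),e\ra=\eta\big(g[w](t)e\big),\qquad e\in V.
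\]

The group $\G$ itself corresponds to $I=[0,1]$ and the constant system $\xi$ given by the inclusion $V\subset\g$. We write $\gamma_u=y^\xi_u$, $\E=\E^\xi$ and $\Phi_\lambda=\Psi^\xi_\lambda$. Then
\[
d_0^2(p)=\min\{\|u\|^2:\ \E(u)=p\}.
\]
The minimizers are the \emph{minimizing controls}. Their trajectories are the constant speed minimizing geodesics from $0$. Such a geodesic is \emph{normal} if $u=\Phi_\lambda(u)$ for some $\lambda\in\g^*$.

Fix a basis $e_1,\dots,e_m$ of $V$. A set $\mathcal S\subset\Hom(V,\h)$ is \emph{balanced} if
\begin{equation}\label{bal2}
\sum_{i=1}^m[Ae_i,\Ad_yBe_i]=0\qquad\text{for all }A,B\in\mathcal S,\ y\in\h .
\end{equation}
Equivalently, one may replace $\Ad_y$ by an arbitrary product, possibly empty, of operators $\ad Y$. Indeed, the two families of operators have the same linear span. A system is balanced if its values lie in a balanced set. Condition \eqref{bal} says that $\xi$ is balanced.

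Since each $\Ad_y$ is an automorphism, \eqref{bal2} passes from $\mathcal S$ to the linear span of $\{\Ad_yA:y\in\h,\ A\in\mathcal S\}$. It is not affected by adding a central component. Hence \emph{if $g$ is balanced, so are $g[w]$ and $\hat g[w]$.}

\begin{example}\label{ex:complex}
In step 2 every term of \eqref{bal} vanishes. Suppose now that $\g$ is a complex stratified Lie algebra, and let $b_1,\dots,b_l$ be a complex basis of $V$. Then
\[
[\mathrm i b_j,\Ad_p(\mathrm i b_j)]=-[b_j,\Ad_pb_j],
\]
so \eqref{bal} holds for the real basis $b_1,\mathrm ib_1,\dots,b_l,\mathrm ib_l$.
\end{example}

\begin{example}\label{ex:YM}
Suppose that $\g$ is metabelian, that is, $[\g,\g]$ is abelian. This is automatic in step 3. The operators $\ad v$ then commute on $[\g,\g]$. If $D$ is a product of such operators and $v\in V$, we get
\[
\sum_i\big[e_i,D[v,e_i]\big]=-D\sum_i[e_i,[e_i,v]].
\]
So $\G$ is balanced as soon as $\sum_i[e_i,[e_i,v]]=0$ for all $v\in V$.
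\end{example}

\begin{example}\label{ex:rank3}
Let $s\geq2$ and $V=\R^3$. Let $\mathfrak a$ be the dual of the space of harmonic polynomials of degree at most $s-1$, taken modulo constants. On $\g=V\oplus\mathfrak a$ set $[\mathfrak a,\mathfrak a]=0$ and
\[
[v,w](P)=(v\times w)\cdot\nabla P(0),\qquad [v,\phi](P)=\phi(\partial_vP)\qquad(v,w\in V,\ \phi\in\mathfrak a).
\]
The Jacobi identity reduces to $\Delta P(0)=0$ and the commutation of derivatives. The algebra is generated by $V$. For $2\le j\le s$, its $j$-th layer is dual to the homogeneous harmonic polynomials of degree $j-1$. So it has rank 3 and step $s$. Finally,
\[
\sum_i[e_i,[e_i,v]](P)=\sum_i(e_i\times v)\cdot\nabla\partial_iP(0)=0
\]
because the Hessian is symmetric. By Example \ref{ex:YM}, this group and its products with Euclidean spaces are balanced.
\end{example}

\subsection{H-semiconcavity and measure contraction}

\begin{definition}
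A continuous function $U:\G\to\R$ is \emph{h-semiconcave} if there is $C\ge0$ such that
\[
U(p\cdot h)+U(p\cdot h^{-1})-2U(p)\le C|h|^2\qquad\text{for all }p\in\G,\ h\in V.
\]
\end{definition}

\begin{definition}[\cite{O07}]
The group $\G$ satisfies $\MCP(0,N)$ if the following holds for every $p\in\G$ and every Borel set $A$ with $0<\mathcal L(A)<\infty$. There is a probability measure on the constant speed minimizing geodesics $\sigma:[0,1]\to\G$ with $\sigma(0)=p$ under which $\sigma(1)$ is uniformly distributed in $A$, and the law of $\sigma(t)$ is at most $t^{-N}\mathcal L/\mathcal L(A)$ for each $t\in(0,1]$.
\end{definition}

\section{H-semiconcavity of squared CC distance along tame geodesics}\label{sec:tame}

From now on $\G$ is balanced. We begin with sequences of geodesics that solve one fixed polynomial equation with bounded data.

\begin{definition}
A sequence of functions $\psi_k:[0,1]\to\R^l$ is \emph{tame} if $\psi_k=P\circ\omega_k$, where $P$ is a fixed polynomial map and the $\omega_k:[0,1]\to\R^d$ are uniformly bounded trajectories of a fixed polynomial vector field.
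\end{definition}

\begin{theorem}\label{tamecase}
Let $(u_k)$ be a tame sequence of minimizing controls with $\|u_k\|=1$, and let $p_k=\E(u_k)$. Then there is a constant $C$ such that, along a subsequence,
\[
d_0^2(p_k\cdot h)\le1+2\la u_k(1),h\ra+C|h|^2\qquad\text{for all }h\in V.
\]
\end{theorem}

The proof takes place in a universal algebra. For $M\ge1$, consider the free nilpotent Lie algebra of step $s$ on generators $Z_{ai}$, where $1\le a\le M$ and $1\le i\le m$. Let $\y_M$ be its quotient by the ideal generated by the elements
\begin{equation}\label{rel}
\sum_{i=1}^m[Z_{ai},DZ_{bi}],
\end{equation}
where $D$ is any product, possibly empty, of operators $\ad Z_{cj}$. These elements are homogeneous of degree at least 2. Thus $\y_M$ is stratified and the $Z_{ai}$ form a basis of its first layer. We use the homogeneous norm $|y|_*=\sum_j|y^{(j)}|^{1/j}$, where $y^{(j)}$ is the component of $y$ in the $j$-th layer.

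Define $\iota_a:V\to\y_M$ by $\iota_ae_i=Z_{ai}$. The set $\{\iota_1,\dots,\iota_M\}$ is balanced. Conversely, if $\{A_1,\dots,A_M\}\subset\Hom(V,\h)$ is balanced, there is a unique homomorphism $\pi:\y_M\to\h$ with $\pi\iota_a=A_a$.

Let $\mathrm O(m)$ be the orthogonal group of $V$ with respect to the basis $e_i$. It acts on $\y_M$ by graded automorphisms through $O\iota_av=\iota_aOv$, since it preserves the ideal generated by \eqref{rel}.

\begin{lemma}\label{noinv}
The average of every $\mathrm O(m)$-orbit in $\y_M$ is zero.
\end{lemma}

\begin{proof}
It suffices to average a bracket $[\iota_{a_1}v_1,[\dots,[\iota_{a_{j-1}}v_{j-1},\iota_{a_j}v_j]\dots]]$. The average of $Ov_1\otimes\dots\otimes Ov_j$ is an invariant tensor. By the first fundamental theorem of invariant theory \cite{W46}, it vanishes if $j$ is odd. If $j$ is even, it is a linear combination of tensors obtained by pairing the $j$ slots and placing $\sum_ie_i\otimes e_i$ in each pair. In each such term, fix the indices of all pairs except the one containing the last slot, and sum over that pair. The result is a product of operators $\ad Z_{cl}$ applied to an element of the form \eqref{rel}, so it is zero.
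\end{proof}

A \emph{model system} is a system in $\y_M$ of the form $f(t)=\sum_a\varphi_a(t)\iota_a$ with $\varphi_a\in L^2(I)$. It is \emph{nondegenerate} if $\varphi_1,\dots,\varphi_M$ are linearly independent on every subinterval. Its endpoint map $F=\E^f$ satisfies
\[
F(rv)=\delta_rF(v),\qquad F(Ov)=OF(v),\qquad |F(v)|_*\le C\|fv\|_{L^1}.
\]
Also $F(v_1+v_2)=F(v_1)\cdot F(v_2)$ if the support of $v_1$ lies to the left of that of $v_2$.

\begin{lemma}\label{control}
Let $f$ be a nondegenerate model system, with endpoint map $F$.
\begin{enumerate}[\rm(i)]
\item There are regular controls $v$ of arbitrarily small norm with $F(v)=0$.
\item There is a constant $C$ with the following property. For every model system $\tilde f$ in $\y_M$ that is close enough to $f$ in $L^2$, and every $y\in\y_M$, some control $v$ satisfies $\E^{\tilde f}(v)=y$ and $\|v\|\le C|y|_*$.
\end{enumerate}
\end{lemma}

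\begin{proof}
The restriction of $f$ to a subinterval is nondegenerate. So each step below applies to all subintervals.

\emph{Step 1: regular controls exist.} Let $I=[a,b]$. For $\tau<b$ and $w$ supported in $[a,\tau]$, put
\[
T(\tau,w)=\Big\{\int_a^\tau f[w]v\,dt:\ v\in L^2\Big\}.
\]
Choose $(\tau,w)$ so that $T=T(\tau,w)$ has maximal dimension. Take consecutive intervals $J_1,\dots,J_s$ in $(\tau,\tau')$, where $\tau'<b$, and controls $v_l$ supported in $J_l$. For $j\le s$ and $w'=w+r_1v_1+\dots+r_{j-1}v_{j-1}$, the space $T(\tau',w')$ contains $T$ and hence equals it. Therefore
\[
\Ad_{F(w)}\Ad_{F(r_1v_1)}\cdots\Ad_{F(r_{j-1}v_{j-1})}\int fv_j\,dt\in T.
\]
Differentiating once in each $r_l$ at zero gives $\Ad_{F(w)}[Y_1,[\dots,Y_j]]\in T$, where $Y_l=\int fv_l\,dt$. By nondegeneracy each $Y_l$ ranges over the whole first layer. Thus $T=\y_M$.

\emph{Step 2: $F$ is onto.} We show by induction on $j$ that, on every interval, $F$ is onto modulo the layers above $j$. The case $j=0$ is trivial. Assume the claim for $j-1$ and work modulo the layers above $j$. The $j$-th layer $\z$ is then central. For an interval $J$, let $K_J$ be the set of elements of $\z$ reached by controls supported in $J$. It is an $\mathrm O(m)$-invariant cone.

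This cone has interior points in $\z$. Indeed, by Step 1 the set reached on the first half of $J$ has an interior point $y$. By induction, some $v$ supported in the second half gives $y\cdot F(v)\in\z$. Now replace $y$ by $y+\zeta$, with $\zeta\in\z$ small.

A linear functional that is nonnegative on $K_J$ has mean zero on each orbit, by Lemma \ref{noinv}. So it vanishes on $K_J$, and hence on $\z$. It follows that $K_J$ positively spans $\z$.

We now use B\'ar\'any's theorem \cite{B82}: if a vector of $\R^l$ lies in the positive span of each of $l$ sets, then it lies in the positive span of $l$ vectors, one taken from each set. Split $J$ into $l=\dim\z$ consecutive intervals $J_1,\dots,J_l$. We obtain $\z=K_{J_1}+\dots+K_{J_l}\subset K_J$. To reach an arbitrary point, reach it modulo $\z$ on the first half of the interval and correct the error on the second half. This completes the induction.

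\emph{Step 3.} Take a regular control on the first half of $I$, and return to $0$ on the second half by Step 2. This gives a regular $v_0$ with $F(v_0)=0$. Its multiples $rv_0$, $r>0$, prove (i). By the implicit function theorem at $(f,v_0)$, there are $\eps,R>0$ such that every $y$ with $|y|_*\le\eps$ equals $\E^{\tilde f}(v)$ for some $\|v\|\le R$, provided $\tilde f$ is close to $f$. Dilations give (ii).
\end{proof}

Every nonzero balanced system $g$ in $\h$ is the image of a model system. Choose an orthonormal basis $\varphi_1,\dots,\varphi_M$ of the subspace of $L^2(I)$ spanned by the matrix entries of $g$. Then $g=\sum_a\varphi_aA_a$ with $A_a=\int\varphi_ag\,dt$, and the set $\{A_a\}$ is balanced. Hence
\[
g=\pi\circ f,\qquad y^g_v=\pi(y^f_v),
\]
where $f=\sum_a\varphi_a\iota_a$ and $\pi\iota_a=A_a$. We call $(f,\pi)$ a \emph{lift} of $g$. Lifts have the following properties.
\begin{enumerate}[(L1)]
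\item If $g$ is analytic, then $f$ is analytic and nondegenerate.
\item If $g$ vanishes on no subinterval, then its restriction to some subinterval has a nondegenerate lift. It suffices to choose a subinterval for which $M$ is minimal.
\item Let $(g_k)$ be tame and $c_k\ne0$. Along a subsequence, the lifts $f_k$ of $c_kg_k$ have the same $M$, form a tame sequence, and converge uniformly to an analytic nondegenerate model system.
\end{enumerate}
Property (L3) follows from Lemma \ref{tame}. The coefficients of $f_k$ are $L^2$-normalized linear combinations of the entries of $g_k$, and their limits are analytic and orthonormal.

\begin{proof}[Proof of Theorem \ref{tamecase}]
By Lemma \ref{tame}, the balanced systems $\hat\xi[u_k]$ form a tame sequence. Let $(f_k,\pi_k)$ be their lifts, and pass to a subsequence as in (L3). For $h\in V$, the element $f_k(1)h$ lies in the first layer and has norm at most $C|h|$. For large $k$, Lemma \ref{control}(ii) gives a control $v$ with $\E^{f_k}(v)=f_k(1)h$ and $\|v\|\le C|h|$, where $C$ is independent of $k$ and $h$. Applying $\pi_k$ and using \eqref{pert}, we find
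\[
\E(u_k+v)=(\Ad_{p_k}h)\cdot p_k=p_k\cdot h,\qquad\la u_k,v\ra=\la u_k(1),h\ra .
\]
Therefore $d_0^2(p_k\cdot h)\le\|u_k+v\|^2\le1+2\la u_k(1),h\ra+C^2|h|^2$.
\end{proof}

\section{Generalization to all minimizing geodesics}\label{sec:gen}

The assumption of tameness can be removed because of the following result.

\begin{theorem}\label{alltame}
Every sequence of minimizing controls of norm one has a tame subsequence.
\end{theorem}

We first study the variational problems that arise from blow-ups. In this section, $f$ is an analytic nondegenerate model system on $[0,1]$, $F=\E^f$, and $\Psi_\eta=\Psi^f_\eta$. The equation $z=\Psi_\eta(z)$ says that $y^f_z$ solves
\begin{equation}\label{ode}
y^{-1}\dot y=f(t)\psi(t,y),\qquad\text{where }\ \la\psi(t,y),e\ra=\eta(\Ad_yf(t)e),
\end{equation}
and that $z=\psi(t,y^f_z)$. This differential equation is polynomial in $y$ and analytic in $t$.

\begin{definition}
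Let $\n\subset\y_M$ be a subspace, with annihilator $\n^\perp$, and let $\beta\in\y_M^*$. A control $z$ is \emph{minimal} for $(f,\n,\beta)$ if
\[
\tfrac12\|z\|^2\le\tfrac12\|z'\|^2-\beta(Y)\qquad\text{whenever }F(z')=Y\cdot F(z)\text{ with }Y\in\n .
\]
\end{definition}

\begin{proposition}\label{normal}
If $z$ is minimal for $(f,\n,\beta)$, then $z=\Psi_\eta(z)$ for some $\eta\in\beta+\n^\perp$.
\end{proposition}

\begin{proof}
By (L2), there is an interval $I$ on which $\hat f[z]$ has a nondegenerate lift $(f',\pi)$. Let $v_0$ be supported in $I$, and suppose that $Y=\int f[z]v_0\,dt$ lies in $\n$. The element $X=\int f'v_0\,dt$ belongs to the first layer, and $\pi X=(Y,\la z,v_0\ra)$. For $r\in\R$, Lemma \ref{control} gives $v_r$ supported in $I$ with $\E^{f'}(v_r)=rX$ and $\|v_r\|\le C|r|$. By \eqref{pert},
\[
F(z+v_r)=(rY)\cdot F(z),\qquad\la z,v_r\ra=r\la z,v_0\ra .
\]
Minimality yields $r\big(\la z,v_0\ra-\beta(Y)\big)+\frac12C^2r^2\ge0$ for all $r$. Hence $\la z,v_0\ra=\beta(Y)$.

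Thus the functional $v\mapsto\la z,v\ra-\beta(\int f[z]v\,dt)$ on $L^2(I;V)$ vanishes whenever $\int f[z]v\,dt\in\n$. It therefore equals $\nu(\int f[z]v\,dt)$ for some $\nu\in\n^\perp$. So $z=\Psi_\eta(z)$ on $I$, with $\eta=\beta+\nu$.

Let $[a,b]\supset I$ be the largest interval on which this identity holds almost everywhere, and suppose that $b<1$. Solving \eqref{ode} beyond $b$, we extend $z|_{[a,b]}$ to an analytic control $\bar z$ on $J=[a,b+\tau_0]$. Regard $f$ as a system on $J$, and let $(f'',\pi'')$ be a lift of $\hat f[\bar z]$. By (L1), $f''$ is bounded and nondegenerate. For $\tau<\tau_0$ put $v=(z-\bar z)\mathbf 1_{[b,b+\tau]}$. Then
\[
|\E^{f''}(v)|_*\le C\|v\|_{L^1}\le C\sqrt\tau\,\|v\|.
\]
Lemma \ref{control}, applied on $[a,b]$, gives $v'$ supported in $[a,b]$ with
\[
\E^{f''}(v')=\E^{f''}(v),\qquad\|v'\|\le C'\sqrt\tau\,\|v\|,
\]
where $C'$ is independent of $\tau$.

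By \eqref{pert}, the controls $\bar z+v$ and $\bar z+v'$ have the same endpoint on $J$, and $\la\bar z,v\ra=\la\bar z,v'\ra$. They coincide outside $[a,b+\tau]$, and $z=\bar z+v$ on that interval. Hence $z'=z+v'-v$ satisfies $F(z')=F(z)$, and
\[
0\le\|z'\|^2-\|z\|^2=\|v'\|^2-\|v\|^2\le(C'^2\tau-1)\|v\|^2 .
\]
For small $\tau$ this forces $v=0$. The identity $z=\Psi_\eta(z)$ then extends beyond $b$, a contradiction. So $b=1$. The same argument on the left gives $a=0$.
\end{proof}

The second half of this proof is a cut and correction argument of the kind introduced in \cite{LM08}. Here the correction is made along an analytic arc, and it costs much less than the cut saves.

\begin{proposition}\label{compact}
Let $f_k\to f$ uniformly, $\beta_k\to\beta$, and $\n_k\to\n$ in a Grassmannian. Let $z_k$ be minimal for $(f_k,\n_k,\beta_k)$, with $\|z_k\|=1$. Then a subsequence converges strongly in $L^2$ to a control that is minimal for $(f,\n,\beta)$.
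\end{proposition}

\begin{proof}
We first claim that every control $z'$ is a limit of regular controls $z''$ with $F(z'')=F(z')$. By (L2), the system $f[z']$ has a nondegenerate lift $(f',\pi)$ on some interval $I$. The image of $\pi$ contains $f[z'](t)V$ for $t\in I$. Modulo commutators these spaces equal $f(t)V$, and together they span the first layer. So $\pi$ is onto. If $v$ is a small regular zero of $\E^{f'}$, then by \eqref{pert} the control $z''=z'+v$ is regular and $F(z'')=F(z')$. The claim follows from Lemma \ref{control}(i).

Write $F_k=\E^{f_k}$ and pass to a subsequence with $z_k\rightharpoonup z$. Then $F_k(z_k)\to F(z)$. Suppose that $F(z')=Y\cdot F(z)$ with $Y\in\n$. Choose $Y_k\in\n_k$ converging to $Y$, and choose $z''$ as in the claim. The implicit function theorem gives $z_k''\to z''$ with $F_k(z_k'')=Y_k\cdot F_k(z_k)$. By minimality, $\frac12\le\frac12\|z_k''\|^2-\beta_k(Y_k)$. Letting $k\to\infty$ and then $z''\to z'$, we obtain
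\[
\tfrac12\le\tfrac12\|z'\|^2-\beta(Y).
\]
The choice $z'=z$, $Y=0$ shows that $\|z\|=1$, so the convergence is strong. The general inequality then says that $z$ is minimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alltame}]
Suppose that the minimizing controls $u_k$, with $\|u_k\|=1$, have no tame subsequence. We pass to subsequences without changing the notation.

\emph{Step 1: blow-up around an approximation.} An \emph{approximation} consists of a subsequence, a tame sequence of controls $\bar u_k$, and covectors $\lambda_k\in\g^*$ with $\bar u_k=\Phi_{\lambda_k}(\bar u_k)$. No bound on $\lambda_k$ is required. The numbers $\rho_k=\|u_k-\bar u_k\|$ are bounded, and by our assumption they are positive for large $k$. Put
\[
z_k=(u_k-\bar u_k)/\rho_k .
\]
Let $(f_k,\pi_k)$ be a lift of $\rho_k\,\xi[\bar u_k]$, and pass to a subsequence as in (L3). Write $F_k$ and $\Psi^k$ for the maps associated with $f_k$. The homomorphism $\pi_k:\y_M\to\g$ is onto, since $\xi[\bar u_k](0)=\xi$. Let $\n_k=\ker\pi_k$, so that $\n_k^\perp=\{\mu\pi_k:\mu\in\g^*\}$. For every control $w$ and every $\mu\in\g^*$, formula \eqref{pert} gives
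\begin{gather}
\gamma_{\bar u_k+\rho_kw}=\pi_k(y^{f_k}_w)\cdot\gamma_{\bar u_k},\qquad \rho_k\,\xi[\bar u_k+\rho_kw]=\pi_k\circ f_k[w],\label{id0}\\
\rho_k\,\Phi_\mu(\bar u_k+\rho_kw)=\Psi^k_{\mu\pi_k}(w).\label{id1}
\end{gather}

Decompose
\[
\rho_k^{-2}\lambda_k\pi_k=\alpha_k+\beta_k,
\]
where $\alpha_k$ vanishes on commutators and $\beta_k$ vanishes on the first layer. Then $\Psi^k_{\alpha_k}(w)$ does not depend on $w$, and $\Psi^k_{\beta_k}(0)=0$. Taking $\mu=\lambda_k$ and $w=0$ in \eqref{id1}, we get $\bar u_k=\rho_k\Psi^k_{\alpha_k}(w)$ for all $w$. Consequently,
\begin{gather}
\Phi_{\lambda_k+\mu}(\bar u_k+\rho_kw)=\bar u_k+\rho_k\Psi^k_{\beta_k+\rho_k^{-2}\mu\pi_k}(w),\label{id2}\\
\tfrac12\|\bar u_k+\rho_kw\|^2=\tfrac12\|\bar u_k\|^2+\rho_k^2\big(\tfrac12\|w\|^2+\alpha_k(F_k(w))\big).\label{id3}
\end{gather}

Suppose that $F_k(w)=Y\cdot F_k(z_k)$ with $Y\in\n_k$. By \eqref{id0}, $\E(\bar u_k+\rho_kw)=\E(u_k)$. Moreover,
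\[
\alpha_k(F_k(w))-\alpha_k(F_k(z_k))=\alpha_k(Y)=-\beta_k(Y).
\]
Since $u_k$ is minimizing, \eqref{id3} shows that $z_k$ is minimal for $(f_k,\n_k,\beta_k)$.

Call the approximation \emph{admissible} if $(\beta_k)$ is bounded. The choice $\bar u_k=0$, $\lambda_k=0$ is admissible. For an admissible approximation, Propositions \ref{compact} and \ref{normal} give a subsequence along which
\[
(f_k,\n_k,\beta_k,z_k)\to(f,\n,\beta,z),\qquad\|z\|=1,\qquad z=\Psi_\eta(z),\quad\eta\in\beta+\n^\perp .
\]
Define
\[
W=\{\Psi_\nu(z):\ \nu\in\n^\perp\}\subset L^2([0,1];V).
\]
Its dimension is at most $\dim\n^\perp=\dim\g$. Among all admissible approximations and all such subsequences, fix one for which $q=\dim W$ is maximal.

\emph{Step 2: a better approximation.} Choose $\nu^1,\dots,\nu^q\in\n^\perp$ so that the functions $\Psi_{\nu^j}(z)$ form a basis of $W$, and put $\nu^0=\eta-\beta$. Choose $\nu_k^j\in\n_k^\perp$ converging to $\nu^j$, for $0\le j\le q$. For $c\in\R^q$ set
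\[
\eta_k(c)=\beta_k+\nu_k^0+\sum_{j=1}^qc_j\nu_k^j .
\]
By smooth dependence for \eqref{ode}, the equation $w=\Psi^k_{\eta_k(c)}(w)$ has a solution $w_k(c)$ on $[0,1]$ for $|c|\le c_0$ and large $k$. These solutions are uniformly bounded. As maps into $L^2$, they converge in $C^1$ to the corresponding family $w_\infty(c)$ for the limit data, and $w_\infty(0)=z$.

Let $L$ be the differential of $\Psi_\eta$ at $z$. Explicitly,
\[
\la Lv(t),e\ra=\eta\Big(\Big[\int_0^tf[z]v\,d\tau,\ f[z](t)e\Big]\Big).
\]
This is a Volterra operator with bounded kernel, so $\Id-L$ is invertible on $L^2$. Differentiating the equation for $w_\infty(c)$ gives $(\Id-L)\partial_jw_\infty(0)=\Psi_{\nu^j}(z)$. Hence $Dw_\infty(0)$ is injective, with range $(\Id-L)^{-1}W$. After decreasing $c_0$, we have $w_\infty(c)\ne z$ for $0<|c|\le c_0$.

Let $c_k$ minimize $\|z_k-w_k(c)\|$ over $|c|\le c_0$, and put
\[
\bar z_k=w_k(c_k),\qquad\eta_k=\eta_k(c_k),\qquad\eps_k=\|z_k-\bar z_k\|.
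\]
Then $\eps_k\to0$, $c_k\to0$ and $\eta_k\to\eta$. For large $k$ the minimum is interior, so
\begin{equation}\label{orth}
z_k-\bar z_k\perp\partial_jw_k(c_k),\qquad j=1,\dots,q.
\end{equation}
The sequence $(\bar z_k)$ is tame, by \eqref{ode} and Lemma \ref{tame}. So is $\bar u_k'=\bar u_k+\rho_k\bar z_k$. Define $\lambda_k'\in\g^*$ by
\[
\rho_k^{-2}(\lambda_k'-\lambda_k)\pi_k=\eta_k-\beta_k .
\]
By \eqref{id2}, $\bar u_k'=\Phi_{\lambda_k'}(\bar u_k')$. We have thus obtained a new approximation, and we mark its data with primes. In particular $\rho_k'=\eps_k\rho_k$ and $z_k'=(z_k-\bar z_k)/\eps_k$.

\emph{Step 3: the new approximation is admissible.} By \eqref{id0},
\[
\rho_k'\,\xi[\bar u_k']=\eps_k\,\pi_k\circ f_k[\bar z_k].
\]
Let $\varphi'_{k,a}$ be the coefficients of $f_k'$. The maps $B_{k,a}=\int\varphi'_{k,a}f_k[\bar z_k]\,dt$ are bounded in $k$, and for each $k$ they form a balanced set. They define a bounded sequence of homomorphisms $\chi_k:\y_{M'}\to\y_M$ with $\chi_k\iota_a=B_{k,a}$. Comparing values on generators gives
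\begin{equation}\label{factor}
\pi_k'=\pi_k\circ\chi_k\circ\delta_{\eps_k}.
\end{equation}
Hence
\[
(\rho_k')^{-2}\lambda_k'\pi_k'=\eps_k^{-2}(\alpha_k+\eta_k)\circ\chi_k\circ\delta_{\eps_k}.
\]
The functional $\alpha_k\chi_k$ vanishes on commutators. So on the $j$-th layer, $j\ge2$, we have $\beta_k'=\eps_k^{j-2}\eta_k\chi_k$, which is bounded. Along a subsequence we obtain limits $f',\n',\beta',z'$ and a space $W'$, as in Step 1.

\emph{Step 4: the dimension increases.} We first show that $W\subset W'$. Let $\nu\in\n^\perp$ be the limit of $\nu_k=\mu_k\pi_k$. By \eqref{factor}, the covectors
\[
\nu_k'=\eps_k^{-1}\mu_k\pi_k'=\eps_k^{-1}\nu_k\circ\chi_k\circ\delta_{\eps_k}\in(\n_k')^\perp
\]
are bounded. Applying \eqref{id1} to both approximations, we get
\[
(\Psi')^k_{\nu_k'}(z_k')=\rho_k\Phi_{\mu_k}(u_k)=\Psi^k_{\nu_k}(z_k).
\]
In the limit, $\Psi_\nu(z)\in W'$. So $W\subset W'$, and the maximality of $q$ gives $W'=W$.

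Next, we compute $\Phi_{\lambda_k'}(\bar u_k'+\rho_k'w)$ by applying \eqref{id2} to both approximations. This gives
\[
(\Psi')^k_{\beta_k'}(w)=\frac{\Psi^k_{\eta_k}(\bar z_k+\eps_kw)-\Psi^k_{\eta_k}(\bar z_k)}{\eps_k}\longrightarrow Lw .
\]
Thus $\Psi'_{\beta'}=L$. By Proposition \ref{normal}, $z'=Lz'+\Psi'_{\nu'}(z')$ for some $\nu'\in(\n')^\perp$. Therefore $(\Id-L)z'\in W'=W$. On the other hand, \eqref{orth} shows that $z'$ is orthogonal to $(\Id-L)^{-1}W$. It follows that $z'=0$, which contradicts $\|z'\|=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts {\rm(i)} and {\rm(ii)}]
Let $(f,\pi)$ be a lift of the constant system $\xi$. A minimizing control $u$ is minimal for $(f,\ker\pi,0)$. By Proposition \ref{normal}, $u=\Psi_{\lambda\pi}(u)=\Phi_\lambda(u)$ for some $\lambda\in\g^*$. So $\gamma_u$ is normal, and it is analytic by \eqref{ode}. Left translation gives (i).

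We claim that there is $C_0\ge1$ such that every minimizing control $u$, with $p=\E(u)$, satisfies
\begin{equation}\label{support}
d_0^2(p\cdot h)\le d_0^2(p)+2\la u(1),h\ra+C_0|h|^2\qquad\text{for all }h\in V.
\end{equation}
For $p=0$ this holds because $d_0(h)=|h|$. For $p\ne0$, a dilation reduces it to the case $\|u\|=1$. If no constant worked, there would be minimizing controls $u_k$ of norm one for which \eqref{support} fails with $C_0=k$. This contradicts Theorems \ref{alltame} and \ref{tamecase}. Adding \eqref{support} for $h$ and $h^{-1}=-h$ proves (ii), with constant $2C_0$.
\end{proof}

\section{Further consequences and examples}\label{sec:cons}

Put $U=d_0^2/2$ and $N=mC_0$, with $C_0$ as in \eqref{support}. Taking the trace of the semiconcavity estimate gives a comparison theorem for the sub-Laplacian.

\begin{corollary}\label{lap}
There are smooth functions $U_k$, converging to $U$ locally uniformly, such that
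\[
\Delta_HU_k\le N,\qquad|\nabla_HU_k|\le d_0+1/k,\qquad|\nabla_HU_k|^2\to2U\ \text{ in }L^1_{\rm loc}.
\]
In particular, $\Delta_Hd_0^2\le2N$ in the sense of distributions.
\end{corollary}

\begin{proof}
Let $\theta_k$ be a smooth probability density supported in $\{d_0<1/k\}$, and set
\[
U_k(p)=\int U(q^{-1}\cdot p)\,\theta_k(q)\,dq .
\]
Left translations preserve the h-semiconcavity inequality. Hence $X_i^2U_k\le C_0$ for each $i$. Also, $\nabla_HU_k$ is the same average of $\nabla_HU$, and $|\nabla_HU|=d_0$ almost everywhere. The remaining assertions follow.
\end{proof}

The next proposition shows that Theorem \ref{main} reaches beyond the Lipschitz groups of \cite{BR20} and their products. Consider the complex filiform algebra of step $s$. It has a complex basis $X,Y_1,\dots,Y_s$, and its nonzero brackets are $[X,Y_j]=Y_{j+1}$ for $j<s$. We declare the real basis $X,\mathrm iX,Y_1,\mathrm iY_1$ of $V$ to be orthonormal.

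\begin{proposition}\label{filiform}
Let $s\ge4$. This Lie algebra is indecomposable over $\R$, and $d_0$ is not Lipschitz in charts near the point $Y_1$. The geodesic $t\mapsto tY_1$ has an abnormal lift that annihilates all brackets of length at most three. In particular, the Goh condition holds and the Legendre form is zero.
\end{proposition}

\begin{proof}
Suppose that $\g$ is a direct sum of two nonzero real ideals. Neither is abelian, because the center $\C Y_s$ lies in $[\g,\g]$. The last nonzero term of the lower central series of each summand is central. It is also a complex subspace, being spanned by brackets $[a,b]$ with $a\in\g$ arbitrary. So both summands contain $\C Y_s$, which is impossible.

In the coordinates $p=(\sum_jy_jY_j)\cdot(xX)$, horizontal curves satisfy $\dot y_j=x^{j-1}\dot y_1/(j-1)!$. Let $\delta>0$ and write $d_0^2(Y_1+\delta Y_s)=1+\eps$. Along a minimizing geodesic to this point, $\int|\dot y_1|^2\ge1$. Hence $\int|\dot x|^2\le\eps$ and $|x|\le\sqrt\eps$. It follows that
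\[
\delta\le\eps^{(s-1)/2}(1+\eps)^{1/2}.
\]
So $\eps\ge c\,\delta^{2/(s-1)}$ for small $\delta$. Since $d_0(Y_1)=1$ and $2/(s-1)<1$, the distance is not Lipschitz there.

Finally, let $\lambda$ be the real part of the coefficient of $Y_s$. The operator $\Ad_{tY_1}$ preserves $\g_1\oplus\g_2\oplus\g_3$, on which $\lambda$ vanishes. Thus $\lambda\circ\Ad_{tY_1}$ is the required lift.
\end{proof}

\section{Application to the measure contraction property}\label{sec:mcp}

The implication from a sub-Laplacian bound to the MCP is proved in \cite{BR20} by a flow on the set where the distance is smooth. We use the flows of the approximations $U_k$, so that no information on that set is needed.

\begin{proof}[Proof of Theorem \ref{main}, part {\rm(iii)}]
By left invariance we may contract towards $0$. Let $A$ be a Borel set with $0<\mathcal L(A)<\infty$. For $p\in\G$, let $\sigma_k^p$ solve
\[
t\dot\sigma=\sum_i(X_iU_k)(\sigma)\,X_i(\sigma),\qquad\sigma(1)=p.
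\]
The bound $|\nabla_HU_k|\le d_0+1/k$ shows that the solution exists on $(0,1]$. For $p$ in a bounded set, these curves are equibounded and equi-Lipschitz on compact subintervals. By Liouville's formula and Corollary \ref{lap}, the Jacobian of $p\mapsto\sigma_k^p(t)$ is
\[
\exp\Big(-\int_t^1\Delta_HU_k(\sigma_k^p(\tau))\,\frac{d\tau}\tau\Big)\ge t^N .
\]

Let $\Pi_k$ be the law of $\sigma_k^p$ when $p$ is uniformly distributed in $A$. Under $\Pi_k$, the law of $\sigma(t)$ is at most $t^{-N}\mathcal L/\mathcal L(A)$. The measures $\Pi_k$ are tight in $C((0,1];\G)$. A weak limit $\Pi$ satisfies the same density bound and has the same law at time $1$. It remains to show that $\Pi$ is concentrated on minimizing geodesics from $0$.

The gradient bound passes to the limit. So $\Pi$-almost every curve satisfies
\begin{equation}\label{speed}
d(\sigma(t),\sigma(t'))\le\int_t^{t'}d_0(\sigma(\tau))\,\frac{d\tau}\tau,\qquad0<t<t'\le1 .
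\end{equation}
Under $\Pi_k$ we also have
\[
U_k(\sigma(1))-U_k(\sigma(t))=\int_t^1|\nabla_HU_k|^2(\sigma(\tau))\,\frac{d\tau}\tau .
\]
Fix $t$ and consider the continuous functional
\[
\sigma\mapsto U(\sigma(1))-U(\sigma(t))-\int_t^12U(\sigma(\tau))\,\frac{d\tau}\tau .
\]
By Corollary \ref{lap} and the density bound, it tends to zero in $\Pi_k$-probability. So it vanishes $\Pi$-almost surely, first for all rational $t$ and then for all $t$ by continuity. Solving this integral equation gives $d_0(\sigma(t))=t\,d_0(\sigma(1))$. By \eqref{speed}, the curve $\sigma$ has speed at most $d_0(\sigma(1))$. Hence it extends to a constant speed minimizing geodesic from $0$ to $\sigma(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first two assertions follow from Theorem \ref{main} and Examples \ref{ex:complex} and \ref{ex:YM}. Part (a) follows from Example \ref{ex:rank3}, and part (b) from Proposition \ref{filiform}.
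\end{proof}

\appendix

\section{Properties of tame sequences}\label{app}

The proof of part (iii) below is the chain of ideals argument used by Novikov and Yakovenko \cite{NY99}.

\begin{lemma}\label{tame}
Let $\psi_k:[0,1]\to\R^l$ be a tame sequence.
\begin{enumerate}[\rm(i)]
\item Let $R$ be a fixed polynomial map and $(c_k)$ a bounded sequence of vectors. Then $R(\psi_k,c_k)$ is tame. Uniformly bounded solutions of $\dot x_k=R(x_k,\psi_k,c_k)$ form a tame sequence. Finitely many tame sequences are jointly tame.
\item A subsequence of $(\psi_k)$ converges uniformly to a function analytic on a neighborhood of $[0,1]$.
\item If $c_k\in\R^l$ are arbitrary and $c_k\cdot\psi_k$ is bounded in $L^2$, then $c_k\cdot\psi_k$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), adjoin the new unknowns to the defining system, treating constants as variables with zero derivative. For (ii), pass to a subsequence along which the initial points $\omega_k(0)$ converge. The trajectories then converge uniformly to a trajectory of the same polynomial field.

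For (iii), adjoin the normalized vectors $c_k/|c_k|$ as constants, choosing any unit vector if $c_k=0$. We may then write $\phi_k:=c_k\cdot\psi_k=\kappa_kP(\omega_k)$. Here $\kappa_k\in\R$, $P$ is a scalar polynomial, and the $\omega_k$ are bounded trajectories of a polynomial field $X$. By Hilbert's basis theorem, there are $r\ge1$ and polynomials $Q_j$ with $X^rP=\sum_{j<r}Q_jX^jP$. Therefore
\begin{equation}\label{linear}
\phi_k^{(r)}=\sum_{j<r}Q_j(\omega_k)\,\phi_k^{(j)},
\end{equation}
and the coefficients of this equation are uniformly bounded.

The sequence $(\phi_k)$ is bounded in $C^{r-1}$. Otherwise, along a subsequence, the functions $\phi_k/\|\phi_k\|_{C^{r-1}}$ would tend to zero in $L^2$. By \eqref{linear} they are bounded in $C^r$, so they would tend to zero in $C^{r-1}$, which is absurd. Thus $(\phi_k,\dots,\phi_k^{(r-1)})$ is a bounded solution of a polynomial system with tame coefficients, and (i) applies.
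\end{proof}

\end{document}
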